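# Every closed 4-manifold contains exotic orientable surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed smooth 4-manifold contains infinitely many connected orientable surfaces that are topologically isotopic and pairwise smoothly inequivalent. They exist in every sufficiently large genus. The proof combines surgery on loops with irregular branched coverings.

## 1. Introduction

Smooth surfaces in a 4-manifold are *exotic* if they are topologically ambient isotopic but no diffeomorphism of the 4-manifold carries one to another. We determine which closed 4-manifolds contain exotic surfaces: all of them do.

**Theorem 1.** *Let N be a closed connected smooth 4-manifold, orientable or not. For every sufficiently large g there are smoothly embedded, closed, connected, oriented, null-homologous surfaces F₁, F₂, … ⊂ N of genus g such that:*

1. *any two are topologically ambient isotopic, by an isotopy supported in a 4-ball;*
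2. *the pairs (N, Fᵢ) are pairwise non-diffeomorphic.*

**Previous results.** Exotic closed orientable surfaces have been constructed in special ambient manifolds. Examples come from rim surgery and its variants (Fintushel–Stern [12], Kim–Ruberman [20], Baykur–Sunukjian [5]). Hoffman–Sunukjian found null-homologous tori [17], and Auckly–Kim–Melvin–Ruberman [4] and Torres [28] found spheres in stabilized manifolds. See [30] for examples in certain non-orientable manifolds.

In S⁴, Finashin–Kreck–Viro [10] found exotic non-orientable surfaces, and Miyazawa [24] found infinitely many exotic projective planes. Juhász–Miller–Zemke [19] and Hayden [16] found exotic orientable surfaces with boundary in B⁴. The closed orientable case in S⁴ is a long-standing question; see [16, §1.1].

In 2026 OpenAI announced exotic homotopy 4-spheres, together with a companion preprint on knotted 2-spheres; see [31, 32]. I have not seen those preprints, and nothing here depends on them. If they contain exotic 2-knots in S⁴, they have priority for the existence of some exotic orientable surface in S⁴.

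**What is new.** Theorem 1 has no hypothesis on the fundamental group, intersection form, orientability or smooth invariants of N. To my knowledge, no earlier result gives even one exotic pair in an arbitrary closed 4-manifold. The case N = S⁴ gives infinite orientable families in every large genus. Our surface groups are non-abelian, so the theorem does not address the smooth unknotting conjecture.

**Method.** Torres [28] performs surgery on a loop in each member of an exotic family of non-simply-connected manifolds. The ambient manifold becomes standard, while a surface remembers the manifold it came from. His surface is the belt sphere of the surgery.

We use instead a surface that *links* the surgery loops, and recover the lost information in a branched cover (Proposition 8). This operation can be composed with other branched coverings, which lets us descend from a stabilized manifold to N itself.

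Several other ideas are borrowed.

- Replacing a 2-handle by a cork to obtain a Stein structure is due to Akbulut–Yasui [3].
- Trivializing a knot surgery by a topological disc follows [19].
- The use of the reflection trick with a chamber that embeds in S⁴ follows Davis–Hayden–Huang–Ruberman–Sunukjian [8].
- Modifying branch surfaces by handles, and removing their double points in pairs, go back to Montesinos [25] and Iori–Piergallini [18].

**Conventions.** Everything is smooth unless stated otherwise. In Sections 2 and 3, homology has rational coefficients unless indicated. We use freely that homotopic links in a 4-manifold are isotopic, and that a surface can be isotoped off a neighbourhood of a graph.

## 2. The local piece

For a closed oriented 4-manifold Y with b⁺ > 1, regard the Seiberg–Witten invariant SW(Y) as an element of the group ring ℤ[H₂(Y;ℤ)/torsion]. Write E(K) for the exterior of a knot K ⊂ S³, and Δ_K for its Alexander polynomial. We use three facts.

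**(S1)** Let T ⊂ Y be a torus with trivial normal bundle and non-torsion class t. Replacing T×D² by S¹×E(K), with the longitude of K glued to ∂D², multiplies SW(Y) by ±Δ_K(t²). This is the knot surgery formula [13]. Without assumptions on π₁, it follows from [23, 27].

**(S2)** If SW(Y) ≠ 0, every embedded 2-sphere with trivial normal bundle is rationally null-homologous [11].

**(S3)** Every Stein domain of real dimension four embeds in a minimal complex surface Z of general type with b⁺ > 1 [22]. For such a surface, SW(Z) = ±k ± k⁻¹, where the canonical class k is non-torsion [29].

**Lemma 2.** *There are a contractible Stein domain C and a framed knot κ ⊂ ∂C with the following properties.*

(a) *The knot κ is Legendrian, and its framing is the contact framing.*

(b) *C contains a topologically embedded 2-handle whose attaching region is the framed neighbourhood νκ.*

(c) *C embeds smoothly in a standard 2-handle h, with νκ as the framed attaching region. The closure of h∖C is S¹×B³, and the belt circle of h generates its fundamental group.*

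*Proof.* Take the Akbulut cork [1]. Its diagram consists of two unknots with linking number one, one dotted and one 0-framed. Let κ be the 0-framed meridian of the dotted circle. In the usual Stein diagram, κ is a horizontal strand through the 1-handle and has Thurston–Bennequin number zero [2]. This gives (a).

Exchanging the dot and the zero gives a contractible manifold C′ with the same boundary. In C′, the framed knot κ bounds a thickened cocore. The identity of the boundary extends to a homeomorphism C′ → C by Freedman [14]. This gives (b).

Attach a 2-handle h′ to C along κ. It cancels the 1-handle, so C∪h′ = S²×D². Complete this to S⁴ by adding S¹×B³. The ball h = S⁴∖int h′ contains C and is a standard 2-handle with attaching region νκ.

The manifold S⁴∖int C is acyclic. It is obtained from S¹×B³ by attaching h′ along the belt circle of h. That circle therefore generates π₁(S¹×B³). ∎

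Let α and β be the coordinate circles of T² = ℝ²/ℤ². Put I = [−1,1] and V = T²×I×I. Attach 2-handles to V along α×(1,0) and β×(−1,0), using the constant framings in ∂V = T³. Call the result P⁰.

Attaching three-dimensional 2-handles to T²×I along α×1 and β×(−1) gives S²×I. Hence P⁰ ≅ S²×I×I. Embed it standardly in S⁴, with complement S¹×B³.

Replace both 2-handles by copies of (C,κ), with compatible orientations. This gives

$$P\subset P^0\subset S^4 .$$

The manifold P is simply connected and has connected boundary. The group H₂(P;ℤ) ≅ ℤ is generated by the class τ of T². By Lemma 2(c) and van Kampen's theorem,

$$\pi_1(S^4\setminus P)\cong\mathbb Z. \tag{1}$$

For n ≥ 1, let Kₙ be the twist knot with Alexander polynomial nt − (2n−1) + nt⁻¹. Replace a small neighbourhood T²×D² of the core torus of V by S¹×E(Kₙ). Glue the meridian to α, the S¹ factor to β, and the longitude to ∂D². Denote the resulting manifolds by Pₙ ⊂ P⁰ₙ.

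**Lemma 3.** *There are a homeomorphism Pₙ → P and a diffeomorphism P⁰ₙ → P⁰, each equal to the identity on the boundary.*

*Proof.* Let W be V together with a 2-handle along α. It lies smoothly in P⁰, and topologically in P by Lemma 2(b). It suffices to show that the knot surgery preserves W up to diffeomorphism relative to its boundary.

Write E(Kₙ) = B³∖νk for a knotted arc k, and write S¹ as a union of two intervals J₁ and J₂. The 2-handle along the meridian is J₁×νk. Thus the surgered W is

$$(S^1\times B^3)\setminus(J_2\times\nu k).$$

This is the exterior of a framed arc in S¹×B³.

Crossing changes of k are realized by isotopies in S¹×B³ fixing the boundary. Each changes the Seifert framing by two full twists, which is trivial in π₁SO(3). The framed arc is therefore isotopic to the one for the unknot. Isotopy extension gives the required diffeomorphism. ∎

Glue two copies of P along their faces T²×I×{1}, using (x,y,s) ↦ (x,−y,s). Call the result A. The gluing reverses orientation, so both copies of P are positively oriented in A. Their torus classes satisfy

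$$\tau_1+\tau_2=0\quad\text{in }H_2(A;\mathbb Z). \tag{2}$$

Let Aₙ be obtained by replacing both copies by Pₙ. Both A and Aₙ are simply connected.

Both also embed in S⁴. Indeed, the corresponding union of two copies of P⁰ embeds in S²×I×[−1,3], and Lemma 3 applies to each copy.

The manifold A is Stein. To see this, regard it as T²×D² with copies of C attached along two parallel α-curves and two parallel β-curves. Give T²×D² the Stein structure whose boundary contact form is cos θ dx + sin θ dy. Place the α-curves at θ = π/2 and the β-curves at θ = 0. They are then Legendrian, with constant contact framings.

Gluing C along one of these curves amounts to taking a boundary sum with C and attaching a 2-handle along the connected sum of that curve with κ. The framing is the sum of the two contact framings. This is one less than the contact framing of the Legendrian connected sum. Eliashberg's criterion [15] therefore applies.

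Attach further Stein 2-handles along knots generating H₁(∂A;ℤ). Every class in H₂(A,∂A) then extends to a closed class in the enlarged domain. So every nonzero class in H₂(A) pairs nontrivially with a closed class. By (S3), we obtain

$$A\subset Z,\qquad H_2(A)\to H_2(Z)\ \text{injective}.$$

Put Zₙ = (Z∖A)∪Aₙ. By Lemma 3, H₂(Aₙ) → H₂(Zₙ) is also injective.

An ***n-target*** is a manifold Z # k(S¹×S³) or Zₙ # k(S¹×S³), with k ≥ 0.

**Lemma 4.** *In an n-target:*

(a) *every embedded sphere with trivial normal bundle is rationally null-homologous;*

(b) *if m is a prime not dividing n, every embedding of Pₘ sends τ to zero in rational homology.*

*Proof.* The core circles of the S¹×S³ summands can be moved off the sphere. They can also be moved off Pₘ, which is simply connected with connected boundary. Surgery on these circles preserves H₂, so we may assume k = 0.

By (S1), SW(Zₙ) = ±SW(Z)·Δ_{Kₙ}(t²)². Thus (a) follows from (S2).

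Choose a translation-invariant total order on integral H₂ modulo torsion. Leading coefficients in the group ring are then multiplicative. The leading coefficient of SW(Z) is ±1, and that of SW(Zₙ) is ±n².

Suppose Pₘ embeds with τ ≠ 0. Replace it by P and apply (S1) to the resulting manifold. This shows that the original invariant is divisible by Δ_{Kₘ}(u²) for some nontrivial group element u. Its leading coefficient is then divisible by m, a contradiction. ∎

## 3. An obstruction in the universal cover

For a closed connected 4-manifold M with universal cover M̃, define

$$\mathcal H(M)=H_2(\widetilde M)\big/\langle\text{embedded 2-spheres with trivial normal bundle}\rangle .$$

Call M ***n-good*** if every relatively compact open set U ⊂ M̃ satisfies the following conditions.

**(G1)** U embeds in #k(S¹×S³) for some k ≥ 0.

**(G2)** If a ∈ H₂(U) has nonzero image in 𝓗(M), some embedding of U in an n-target sends a to a nonzero class.

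Embeddings need not preserve orientation.

A *marked manifold* is a closed 4-manifold M with finitely many disjoint embeddings of P, called its marks. There may be no marks. Write Mₙ for the result of replacing every mark by Pₙ.

A connected marked manifold M is ***good*** if, for every n ≥ 1:

- Mₙ is n-good;
- the class τ of every lifted copy of Pₙ is nonzero in 𝓗(Mₙ).

A disconnected marked manifold is good if its components are. An unmarked manifold with universal cover diffeomorphic to ℝ⁴ is good.

**Lemma 5.** *If M is connected, good, and has a mark, then the manifolds Mₙ, for n prime, are pairwise non-diffeomorphic.*

*Proof.* A diffeomorphism Mₘ → Mₙ gives a copy of Pₘ in the universal cover of Mₙ whose class is nonzero in 𝓗(Mₙ). By (G2) and Lemma 4(b), m = n. ∎

**Lemma 6.** *There is a good, connected, oriented, stably parallelizable manifold Q₀ with exactly two marks. Both marks are positively oriented, and τ₁+τ₂ = 0 in H₂(Q₀;ℤ).*

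*Proof.* Add an outer collar to A and apply Davis's reflection trick [7] to a flag triangulation of its boundary. Let Q₀ be the quotient of the Davis manifold by the commutator subgroup of the right-angled Coxeter group.

If ρ₁,…,ρᵣ are defining functions for the mirrors of A, then

$$Q_0=\{(a,t)\in A\times\mathbb R^r : t_i^2=\rho_i(a)\text{ for all }i\}.$$

These equations are transverse, and A embeds in ℝ⁴. Hence Q₀ is stably parallelizable. Mark the two copies of P in one chamber. Equation (2) gives the homological assertion.

The Davis manifold is an increasing union of compact submanifolds Dⱼ, each a boundary sum of chambers; see [7] and [8, §3]. The identification there is PL, which suffices because PL 4-manifolds have unique smoothings. After the knot surgeries, each summand is ±A or ±Aₙ. The union is simply connected, so it is the universal cover.

Each Dⱼ embeds in S⁴, which proves (G1). A nonzero class in H₂(Dⱼ) has a nonzero component in some summand. Embed that summand in Z or Zₙ, and embed the other summands in small balls outside it. This embeds Dⱼ in an n-target and detects the class, proving (G2).

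In particular, the class τ of a mark is detected on every Dⱼ containing it. By Lemma 4(a), it is not a combination of spheres with trivial normal bundle. ∎

We next give a condition under which surgery preserves goodness. Attach five-dimensional 1-handles and then 2-handles to M×[0,1] along M×1, away from the marks. Suppose the resulting cobordism W is connected, and let M′ be its upper boundary.

Form a 2-complex 𝒦 with a vertex for each component of M, an edge for each 1-handle, and a 2-cell for each 2-handle. The boundary path of a 2-cell records the transverse crossings of the attaching circle with the belt 3-spheres, without cancellation.

A *free edge* for a finite set of 2-cells is an edge occurring exactly once in total in their boundary paths.

**Lemma 7.** *Suppose every finite nonempty set of 2-cells in the universal cover of 𝒦 has a free edge. If M is good, then so is M′. In particular, goodness is preserved by 0-surgeries, including connected sums.*

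*Proof.* Fix n and replace all marks by Pₙ. We omit the subscript.

We first make an observation.

> (∗) Suppose finitely many 1- and 2-handles are attached to X×[0,1], and every nonempty set of the 2-handles has a free edge. Then the cobordism is diffeomorphic, relative to X×0, to one with only 1-handles.

Indeed, a free 1-handle and the 2-handle crossing it can be attached last, and they cancel. Induction proves (∗).

Consider the cover of W induced by the universal cover of 𝒦. It is built from copies of the components of M. By (∗), the fundamental group of each copy injects into that of every finite connected subhandlebody containing it. It therefore injects into π₁W.

Consequently, the universal cover W̃ is built on a disjoint union of manifolds Xᵥ, each the universal cover of a component of M. Its upper boundary is the universal cover M̃′, because W is obtained from M′ by adding 3- and 4-handles.

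The free-edge condition persists in W̃. Given finitely many 2-handles, project them to the preceding cover and choose a free edge there. Any lift of that edge which the given handles cross is crossed exactly once. It follows that

$$H_2(\widetilde W)=\bigoplus_v H_2(X_v).$$

The map H₂(M̃′) → H₂(W̃) has kernel spanned by the belt 2-spheres. Write (aᵥ) for the image of a class a. Spheres in Xᵥ can be moved off all attaching regions. Therefore, if every aᵥ vanishes modulo spheres with trivial normal bundle, then a vanishes in 𝓗(M′).

Now let U ⊂ M̃′ be relatively compact and open. Choose finitely many connected, relatively compact open sets Uᵥ ⊂ Xᵥ, and finitely many handles attached to their products with [0,1]. Choose them to form a connected cobordism W₀ ⊂ W̃ whose upper boundary contains U. By (∗), a class a ∈ H₂(U) determines classes aᵥ ∈ H₂(Uᵥ).

Choose embeddings Uᵥ → Yᵥ, where every Yᵥ is of the form #k(S¹×S³), except that one may be an n-target. Attach the same handles to the union of the Yᵥ×[0,1]. The resulting cobordism is orientable, since W₀ is orientable and each Uᵥ is connected.

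By (∗), its upper boundary Y is a connected sum of the Yᵥ and copies of S¹×S³. It contains U. Under H₂(Y) = ⊕H₂(Yᵥ), the components of a are the images of the aᵥ.

Using no n-target proves (G1). If a is nonzero in 𝓗(M′), some aᵥ is nonzero modulo spheres. Choosing Yᵥ to detect that class proves (G2).

Finally, this construction detects the class of any mark on arbitrarily large sets U. By Lemma 4(a), that class is nonzero in 𝓗(M′). ∎

## 4. Recording loop surgery in a branched cover

A *branched covering* will mean a map p: M → N of closed 4-manifolds, with N connected, that is locally either a diffeomorphism or (z,w) ↦ (z²,w). We require its ramification surface R ⊂ M to be oriented.

The covering is *simple* if p|R is an embedding. A simple covering of degree d is determined, up to diffeomorphism, by its branch surface B = p(R) and its monodromy π₁(N∖B) → S_d. Meridians map to transpositions, which we call labels.

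If N is marked, we require p(R) to miss the marks. We then mark M by all their lifts.

We use two standard modifications of a simple covering.

**Adding a sphere.** Cut sheets i and j along a small 3-ball disjoint from B, and reglue them crosswise. This adds a trivial sphere labelled (i j) to B. It changes M by a 0-surgery. The belt 3-sphere is the preimage of the 3-ball in those two sheets.

**Adding a tube.** Take an arc with endpoints on B and interior disjoint from B. Suppose the labels at its ends agree when transported along it. Tube B along the arc, compatibly with its orientation. This changes M by surgery, with some framing, on the loop formed by the two corresponding lifts of the arc.

For the second assertion, take a 4-ball around the arc. Tubing replaces two trivial discs by an unknotted annulus. Their double branched covers are S¹×B³ and D²×S², respectively. The other sheets are unchanged.

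**Proposition 8.** *Let M → N′ be a simple branched covering of marked manifolds, of degree d ≥ 3, with M good. Its branch surface B may be empty. Let N be obtained from N′ by surgery on disjoint framed loops that miss B and the marks and have trivial monodromy.*

*Then, for every sufficiently large g, there is a simple branched covering M′ → N with M′ connected and good. Its branch surface is connected, has genus g, and is homologous to B.*

*Proof.* All constructions take place away from the marks.

*Step 1: add spheres.* Choose a small ball disjoint from B and the loops, with a base point ∗. In it, add a trivial link consisting of:

- spheres z₂,…,z_d, with zₛ labelled (1 s);
- spheres x₁,…,x₂ᵣ, labelled (1 2);
- spheres y₁,…,y₂ᵣ, labelled (1 3).

We choose r later. The same letters denote the standard based meridians.

The z-spheres turn M into a connected manifold M⁺, which is good by Lemma 7. The x- and y-spheres then add 1-handles to M⁺×[0,1]. We name these handles by the same letters. A loop in the upper boundary thus reads a word in the xᵢ and yⱼ.

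*Step 2: insert a commutator on a single sheet.* The loops xᵢz₂ and yⱼz₃ have trivial monodromy. With suitable coorientations, their lifts starting on sheet 1 read xᵢ and yⱼ.

The lifts of xᵢz₂ are null-homotopic on all sheets other than 1 and 2. Those of yⱼz₃ are null-homotopic on all sheets other than 1 and 3. Hence the commutator

$$[x_iz_2,\;y_jz_3]$$

lifts on sheet 1 to a loop reading [xᵢ,yⱼ], and on every other sheet to a null-homotopic loop.

Conjugating by zₛ moves the nontrivial lift to sheet s. We can therefore modify any path through ∗ so that one chosen lift acquires any product of the words [xᵢ,yⱼ] and their inverses. The other lifts are unchanged up to homotopy, and the monodromy is unchanged.

*Step 3: choose tubes.* Join each xᵢ to z₂, and each yⱼ to z₃, by the standard arc through ∗. The corresponding loop upstairs, suitably oriented, reads the single letter xᵢ or yⱼ.

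Join each component of B, and each zₛ with s ≥ 3, to z₂ by an arc through ∗. The z-labels generate S_d. We can therefore make the end labels agree without crossing the 3-balls bounded by the x- and y-spheres. The corresponding loops read the empty word.

Add further arcs of this kind from z₂ to itself, so that tubing along all the arcs gives a connected surface of genus g. Their number is independent of r.

Move the given surgery loops so that they also pass through ∗, avoiding all the 3-balls. Each has d closed lifts, all reading the empty word. Arcs and loops through ∗ will be perturbed to be disjoint.

We now have 4r loops upstairs that each read one letter. The remaining loops read the empty word, and their number L is independent of r.

*Step 4: choose the words.* Take r ≥ 4 with r²−4r ≥ L. For (i,j) ∈ (ℤ/r)², call

$$\{x_{2i-1},x_{2i}\},\qquad \{y_{2j-1},y_{2j}\}$$

the two pairs of *block* (i,j).

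Assign a different block to each loop. Give the loops reading x₂ᵢ₋₁, x₂ᵢ, y₂ⱼ₋₁ and y₂ⱼ the blocks (i,i), (i,i+1), (j−2,j) and (j−3,j), respectively. Give the other loops any unused blocks.

Using Step 2, change the words as follows:

$$a\longmapsto a[a,b][c,e],\qquad \text{empty word}\longmapsto[a,b][c,e].$$

Here {a,c} and {b,e} are the two pairs of the assigned block, in either order. After an isotopy upstairs, the loops read exactly these words.

Let 𝒦 be the resulting presentation complex. The word a[a,b][c,e] contributes the following edges to the link of its vertex:

$$\{a^{-1},a\},\ \{a^{-1},b\},\ \{b^{-1},a^{-1}\},\ \{a,b^{-1}\},\ \{b,c\},$$

$$\{c^{-1},e\},\ \{e^{-1},c^{-1}\},\ \{c,e^{-1}\},\ \{e,a\}.$$

The word [a,b][c,e] contributes the same edges except the first.

These edges are distinct. The first occurs only for the loop that originally read a. Each of the others determines the block. The link is therefore a simple graph.

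Make every 2-cell a regular Euclidean octagon or nonagon with unit sides. Every cycle in the link has length greater than 2π. Hence the universal cover of 𝒦 is CAT(0) [6, Chapter II.5].

Every finite nonempty set of its 2-cells has a free edge. Otherwise, a straight segment in a generic direction could be continued indefinitely within those cells, avoiding vertices. It would be a local geodesic, hence a geodesic ray, contained in a compact set. This is impossible.

*Step 5: perform the surgeries.* Add the tubes and perform surgery on the modified loops in N′. By Lemma 7, the resulting covering manifold M′ is good.

Forgetting the added spheres and tubes, the modified loops are isotopic to the original ones in the complement of B and the marks. Transport the framings along this isotopy. The resulting base is then N, with its given marks.

We inserted only products of conjugates of commutators. Thus each surgery loop has algebraic intersection zero with the 3-ball bounded by each added sphere. Those spheres are null-homologous in the complement of the loops. The new branch surface is therefore homologous to B in N. ∎

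## 5. A branched cover obtained by loop surgery

We use two further published results.

**(K) Stable classification** (Kreck [21, §§3–4]). Let ξ: 𝔅 → BSO be the normal 1-type of a compact oriented 4-manifold. Let X₀ and X₁ be compact connected 4-manifolds with ξ-structures and compatibly identified boundaries. Suppose both maps to 𝔅 are 2-connected and X₀∪−X₁ is ξ-null-bordant. Then the boundary identification extends to a diffeomorphism after adding suitable numbers of S²×S² summands.

Moreover, a ξ-structure that is surjective on π₁ can be made 2-connected by surgery on interior loops.

**(H) Hyperbolization** (Gromov; Davis–Januszkiewicz [9, Theorem B and §4c]). Every closed connected oriented 4-manifold Y receives a degree-one map Q → Y that pulls back the stable tangent bundle to that of Q. Here Q is a closed connected PL manifold with a nonpositively curved piecewise Euclidean metric.

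By Stone [26], the universal cover of Q is PL homeomorphic to ℝ⁴. After smoothing Q, it is therefore diffeomorphic to ℝ⁴.

Call a branched covering p *thin* if:

- its ramification surface R bounds a disjoint union of embedded three-dimensional handlebodies missing the marks;
- the immersion p|R has trivial normal bundle.

Let H₂,…,Hₘ be disjoint three-dimensional handlebodies in a connected oriented 4-manifold Y. Take m copies of Y. For each i, cut copies 1 and i along Hᵢ and reglue them crosswise. This gives a thin covering Y* → Y.

**Lemma 9.** *If every π₁Hᵢ → π₁Y is onto, then Y\* → Y is an isomorphism on π₁ and is onto on π₂. If Y is closed, there is a bordism over Y from m copies of Y to Y\* whose stable tangent bundle is pulled back from Y.*

*Proof.* Equivalently, remove Hᵢ×[−1,1] from sheets 1 and i, and glue the boundaries by reflection in the last coordinate. The assertion about π₁ follows from van Kampen's theorem. Every map S² → Y can be moved off the handlebodies, which gives the assertion about π₂.

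For the bordism, take m copies of Y×[0,1]. For each i, attach Hᵢ×[−1,1]×[0,1], by the identity at one end and the reflection at the other.

This bordism immerses in Y×ℝ. Map each copy of Y×[0,1] by inclusion. On each attached piece, use the identity on Hᵢ and let the remaining rectangle make a U-turn. The immersion gives the bundle identification. ∎

**Proposition 10.** *Mark a closed connected 4-manifold N by the standard embedding P ⊂ P⁰ in a 4-ball. There is a thin covering N⁽¹⁾ → N, with N⁽¹⁾ connected and oriented, such that N⁽¹⁾ is obtained from a connected good marked manifold by surgery on framed loops missing the marks.*

*Proof.* *Step 1: the marked summand.* By (1), there is a solid torus H ⊂ S⁴∖P carrying the fundamental group. Let S be the double cover of S⁴ obtained by regluing along H. It has two positively oriented marks. By Lemma 9, it is spin with signature zero, and the exterior X₁ of its marks has fundamental group ℤ.

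Let X₀ be the exterior of the marks in the manifold Q₀ of Lemma 6. Both boundaries are identified with ∂P ⊔ ∂P.

A generator of H¹(X₁;ℤ) is pulled back from S⁴∖P. It restricts to (θ,θ), where θ generates H¹(∂P;ℤ) ≅ ℤ. The Mayer–Vietoris obstruction to extending (θ,θ) over X₀ is Poincaré dual in Q₀ to ±(τ₁+τ₂). It vanishes by Lemma 6.

Thus X₀ and X₁ have maps to S¹ that agree on their boundaries. Both maps are surjective on π₁. The spin structures also agree on the boundaries, because they extend over P, whose spin structure is unique.

The union X₀∪−X₁ has signature zero by Novikov additivity. Since

$$\Omega_4^{\rm Spin}(S^1)=\Omega_4^{\rm Spin}\oplus\Omega_3^{\rm Spin}\cong\mathbb Z$$

is detected by signature, this union is null-bordant.

Apply (K). Adding an S²×S² summand is itself surgery on a trivial loop. Hence, for all sufficiently large j, the marked manifold

$$S_j=S\,\#\,j(S^2\times S^2)$$

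is obtained from Q₀ by surgery on loops missing the marks. It is still a thin double cover of the marked S⁴: add j trivial 1-handles to H.

*Step 2: the unmarked summand.* Let Y be closed, connected and oriented, with normal 1-type ξ: 𝔅 → BSO. Take Q → Y as in (H).

The Pontryagin–Thom construction identifies Ω₄(ξ)⊗ℚ with H₄(𝔅;ℚ). Since Q → Y has degree one, [Q]−[Y] is torsion. Choose m ≥ 2 with m[Q] = m[Y].

Construct an m-sheeted cover Y* using handlebodies that carry π₁Y. By Lemma 9, the map Y* → 𝔅 is 2-connected and represents m[Y].

The connected sum of m copies of Q represents the same class. It is surjective on π₁, because Q → Y has degree one. By (K), some Y* # k(S²×S²) is obtained from this connected sum by surgery on loops.

*Step 3: assemble the covers.* Write N = N # S⁴, with the mark in the second summand. The double cover from Step 1 gives a thin double cover

$$Y\,\#\,S_j\longrightarrow N,$$

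where Y is a connected sum of two copies of N, independent of j.

Apply Step 2 to Y if it is orientable, and to its orientation cover otherwise. This gives a thin covering Y* → Y. Place the connected-sum ball away from the images of its handlebodies. We obtain a thin composite covering

$$N^{(1)}=Y^*\,\#\,(\pm S_j)\,\#\cdots\#\,(\pm S_j)\longrightarrow Y\,\#\,S_j\longrightarrow N.$$

Take j large enough to supply the stabilizations in both steps. Then N⁽¹⁾ is obtained by loop surgery from a connected sum of copies of Q and ±Q₀. This connected sum is good by Lemmas 6 and 7. ∎

## 6. Proof of Theorem 1

Mark N as in Proposition 10.

### Step 1: a good cover with immersed branch surface

Take the thin covering p₁: N⁽¹⁾ → N of Proposition 10, with ramification surface R₁. Apply Proposition 8 to the trivial three-sheeted covering of the good manifold from which N⁽¹⁾ is obtained.

This gives a simple covering p₂: M⁽²⁾ → N⁽¹⁾ with M⁽²⁾ good. Its branch surface B₂ is connected and null-homologous. In particular, B₂ has trivial normal bundle.

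Since R₁ bounds disjoint handlebodies, we can isotope B₂ off R₁, keeping the marks fixed. The composite q = p₁p₂ is then a branched covering in our sense. Let R be its ramification surface and d its degree.

The immersion q|R has trivial normal bundle. Moreover,

$$(p_2)_*[R]=[B_2]+3[R_1]=0\quad\text{in }H_2(N^{(1)};\mathbb Z). \tag{3}$$

We may perturb q so that q|R has only transverse double points. Indeed, near R the map factors as e∘s. Here e is a tubular immersion of the normal bundle of q|R, and s is a double covering branched along the zero section. Insert between them a diffeomorphism, supported near the zero section, that moves it to a generic section. This does not affect the marks.

### Step 2: pair the double points

Give each double point the local orientation of N in which it is positive. We claim that the double points can be paired by arcs along which these local orientations disagree.

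If N is orientable, equation (3) and the triviality of the normal bundle show that the signed number of double points is zero. The claim follows.

If N is non-orientable, it suffices to show that their number is even, since an arc can be altered by an orientation-reversing loop. Let N̂ be the orientation cover, with involution ι. The map p₁ lifts to N̂. So q|R lifts to a null-homologous immersion f: R → N̂ with trivial normal bundle. This immersion has an even number of double points.

The remaining double points of q|R correspond to unordered pairs {u,v} with f(u) = ιf(v). Extend f to a generic map into N̂×[0,∞) of a compact 3-manifold bounded by R. The unordered pairs satisfying the same equation form a compact 1-manifold, whose boundary is the set just described. That set has even cardinality, proving the claim.

Choose the arcs to be disjoint from one another and from the marks, with interiors missing the branch surface.

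### Step 3: remove the double points

A small sphere around a double point meets the branch surface in a Hopf link. Its two meridians have disjoint transpositions as labels. The preimage of the enclosed ball consists of d−2 balls.

For each pair of double points, remove the two small balls. Glue their boundary spheres by a diffeomorphism that matches the Hopf links and reverses the orientations of both link components. The branch surface becomes an embedded oriented surface B′ in a new manifold N′.

The coverings of the two boundary spheres are isomorphic, so the gluing lifts. We obtain a simple covering of N′. Its total space is obtained from M⁽²⁾ by 0-surgeries, so it is good by Lemma 7.

Both Hopf links have linking number +1 in the chosen local orientations. The gluing therefore preserves these orientations. By Step 2, each chosen arc closes up to an orientation-preserving loop in N′. This loop crosses its own gluing sphere once and misses the others.

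Add to B′ small trivial spheres labelled (1 s), for 2 ≤ s ≤ d. The cover remains good. Their labels generate S_d, so we may multiply the loops by their meridians to make all the loop monodromies trivial.

Choose any framings. Surgery on these loops cancels the 0-surgeries that produced N′ from N. It recovers N with its mark.

The surface B′ is null-homologous in N′. This follows from (3), since collapsing the gluing spheres to points does not change H₂. It is also null-homologous in the complement of the loops, because the linking 2-sphere of each loop bounds a punctured gluing sphere. Thus B′ is null-homologous in N.

Apply Proposition 8 again. For every sufficiently large g, we obtain a simple d-sheeted covering

$$M\longrightarrow N$$

with M connected and good. Its branch surface F is connected, oriented, null-homologous, of genus g, and disjoint from P. The manifold M has d marks.

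### Step 4: the exotic family

Replace P by Pₙ in N, and replace all its lifts in M. This gives a covering Mₙ → Nₙ branched along the same surface F.

Extend the maps of Lemma 3 by the identity. We obtain a homeomorphism hₙ: Nₙ → N that is the identity outside Pₙ, and a diffeomorphism φₙ: Nₙ → N that is the identity outside P⁰ₙ. Define

$$F_n=\varphi_n(F)\subset N.$$

This is a smooth surface. The homeomorphism φₙhₙ⁻¹ carries F to Fₙ and is supported in the fixed 4-ball containing P⁰. By the Alexander trick, it is topologically isotopic to the identity within that ball. Hence all the Fₙ are topologically ambient isotopic, and they are null-homologous of genus g.

The manifold Mₙ is a simple d-sheeted cover of N branched along Fₙ. By Lemma 5, these manifolds are pairwise non-diffeomorphic as n ranges over the primes.

A fixed surface has only finitely many simple d-sheeted branched covers, because the fundamental group of its complement is finitely generated. Each diffeomorphism class of pairs therefore contains (N,Fₙ) for only finitely many primes n. Choosing one surface from each class gives the required infinite family. ∎
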